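# Mott's problem for a macroscopic gas: tracks, stopping power and straggling from the Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A particle of mass $M$ is emitted as a spherical wave into a Poisson gas of quantum atoms, in a chamber of diameter of order $M$. We determine the limit, as $M\to\infty$, of the joint law of all atomic excitations under the full many-body Schrödinger evolution. For a typical configuration of the gas, with probability tending to one, all excited atoms lie along one segment, whose direction is uniformly distributed. When the number of collisions stays bounded, the excitations form a Poisson process on this segment. At fixed density and fixed coupling there are of order $M$ collisions, the particle slows down according to the stopping equation, and the fluctuations are Gaussian.

## 1. Introduction

An α-particle leaves a nucleus as a spherical wave, yet a cloud chamber shows one straight track. Mott [1] proposed to explain this from the Schrödinger equation of the particle and the gas together. Using formal second-order perturbation theory, he found that two atoms are unlikely to be both excited unless they are collinear with the source. A full answer should treat a macroscopic number of atoms and show that a single track is the typical outcome.

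**Previous results.**

- Dell'Antonio, Figari and Teta [2] proved Mott's statement for the second-order term in a model with two ionizable atoms, and asked for an extension to all orders.
- Recchia and Teta [3] treated a fixed number of harmonic oscillators, no two aligned with the source. They found the first-order correction to the wave function, of size $\varepsilon^2$, with error $O(\varepsilon^3)$. In their setting the probability of any excitation is $O(\varepsilon^4)$.
- Cacciapuoti, Carlone and Figari [4] recovered Mott's correlation non-perturbatively in a solvable model with point-like spins. Longer tracks were studied numerically in one dimension [5].
- Ballesteros, Benoist, Fraas and Fröhlich [6], and Benoist, Fraas and Fröhlich [7], derived tracks of many points. Their detector is a prescribed sequence of approximate position measurements, with state reduction after each one.

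There is related work on transport and friction. The kinetic limits [8, 9, 10] describe the particle alone, at vanishing coupling or density, with a bounded mean number of collisions. The friction theorems [11, 12] concern classical Hamiltonian equations.

**What is new.** The theorem below derives a complete track from a time-independent many-body Hamiltonian, with Born's rule used once, at the final time. It gives the direction and length of the track and the statistics of its excitations. It covers the Hamiltonian and initial state of [3], with a radial Schwartz potential, for of order $\varepsilon^{-4}$ randomly placed oscillators. It also covers gases in which neither the density nor the coupling is small. There it yields the stopping equation and the straggling law of the Bohr–Bethe theory [13, 14], with the exact one-atom cross sections. To my knowledge, none of these statements had been proved from a many-atom Schrödinger equation.

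The nuclei are fixed, and the interactions are smooth and of short range. Coulomb interactions are not covered. Ionizable atoms are covered only if the coupling decays with the distance from the particle to the nucleus, which is not assumed in [2].

**Method.** We first change the kinetic energy so that the particle always moves forward in one direction. The Mecke formula then reduces the evolution of observables to the effect of adding one atom to the gas. In relative coordinates and with an exponential weight, this effect solves a strictly damped equation, uniformly in the other atoms (Lemma 5). Errors therefore do not accumulate, and no expansion in the number of collisions is needed. Finally we remove the modification.

Modifying a dynamics to prevent returns goes back to Kesten and Papanicolaou [15] in the classical setting. Comparing evolutions with and without one scatterer is also used there; see, for example, [16]. The change of coordinates is that of Lee, Low and Pines [17], and the weight is in the style of Combes and Thomas [18].

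## 2. Model and theorem

Planck's constant, the atomic size and the atomic energy scale are set to 1. Inner products are linear in the second argument.

### Atoms

An atom has a separable Hilbert space $\mathfrak h$ and a self-adjoint Hamiltonian $K\ge0$, with $\ker K=\mathbb C\phi$ and $\|\phi\|=1$. A particle at relative position $r\in\mathbb R^3$ acts on it by a bounded self-adjoint operator $W(r)$. We assume one of the following.

**(a)** $W$ is a Schwartz function with values in $\mathcal B(\mathfrak h)$. There is a unitary representation $\pi$ of $SO(3)$ that commutes with $K$, fixes $\phi$, and satisfies $\pi(\mathcal R)W(r)\pi(\mathcal R)^*=W(\mathcal Rr)$. The operator $K$ may have continuous spectrum.

**(b)** $\mathfrak h=L^2(\mathbb R^3,dy)$, $K=\frac12(-\Delta_y+|y|^2-3)$ and $W(r)=\mathcal V(r-y)$, with $\mathcal V$ a real radial Schwartz function.

### The gas and the particle

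Fix $0\le n\in C_c^\infty(\mathbb R^3\setminus\{0\})$. The set $\mathcal A$ of nuclei is a Poisson process of intensity $\rho\,n(a/M)\,da$. The symbols $\mathbb P$ and $\mathbb E$ refer to this process. On $\mathcal H=L^2(\mathbb R^3,dx)\otimes\mathfrak h^{\otimes\mathcal A}$ let
$$H=\frac{|p|^2}{2M}+\sum_{a\in\mathcal A}\big(K_a+gW_a(x-a)\big),\qquad p=-i\nabla_x,$$
where the subscript $a$ indicates the tensor factor.

Put $\mu=\rho g^2$ and $\Lambda=\mu M$. The number of collisions is of order $\Lambda$. We let $M\to\infty$ with
$$0<g\le1,\qquad \rho g\le C,\qquad g\to g_*,\qquad \mu\to\mu_*,\qquad \Lambda\to\Lambda_*\in(0,\infty].\tag{2.1}$$
These conditions imply $1/g\le CM$ and $\rho\le CM$.

The initial state is $\psi_M\otimes\phi^{\otimes\mathcal A}$. We assume that $\psi_M$ is a deterministic unit vector and that, for a fixed $v_0>0$,
$$\big\||x|\psi_M\big\|+\big\|(|p|-Mv_0)\psi_M\big\|\le C.\tag{2.2}$$
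We also assume that the law of $p/|p|$ in $\psi_M$ converges weakly to a non-atomic measure $\nu$ on $\mathbb S^2$.

The spherical wave $\psi_M=c_Me^{-|x|^2/2}|x|^{-1}\sin(Mv_0|x|)$ satisfies these assumptions with $\nu$ uniform. Indeed, its Fourier transform is a bounded multiple of $|p|^{-1}\big(e^{-(|p|-Mv_0)^2/2}-e^{-(|p|+Mv_0)^2/2}\big)$.

The macroscopic position and the velocity are $X=x/M$ and $V=p/M$. We write $\operatorname{Op}(f)$ for the quantization of $f(X,V)$ in which $X$ stands to the left of $V$.

### One-atom quantities

For $b\in\mathbb R^3$ and $w\neq0$, let $U_{b,w}(s,s')$ be the propagator of $K+gW(b+sw)$. It describes an atom passed by a classical particle on a straight line. The outgoing state is $\phi+gA(b,w)$, where
$$A(b,w)=-i\int_{\mathbb R}e^{isK}W(b+sw)\,U_{b,w}(s,-\infty)\phi\,ds.\tag{2.3}$$

Let $q=-i\nabla_b$ be the momentum transfer. If $P$ is a polynomial in $q$ whose coefficients are bounded Borel functions of $K$, set
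$$\langle P\rangle_w=|w|\int_{w^\perp}\langle A(b,w),(PA)(b,w)\rangle\,db .$$
For $v=|w|$, the excitation cross section and the stopping power are
$$\sigma_v(dE)=v^{-1}\langle 1_{dE}(K)\rangle_w\quad(E>0),\qquad S(v)=\int E\,\sigma_v(dE).$$
They are well defined by Lemma 1. In the rest of this section they are evaluated at $g=g_*$.

The **stopping equation** is
$$\dot X=V,\qquad \dot V=-\mu_*\,n(X)\,S(|V|)\,V/|V|.\tag{2.4}$$
For $\theta\in\mathbb S^2$, its solution starting at $(0,v_0\theta)$ has the form $(X_\theta,V_\theta)=(\ell_\theta\theta,v_\theta\theta)$. Fix any $t>0$ such that $v_\theta>0$ on $[0,t]$ for all $\theta$. If $\mu_*=0$, every $t$ is allowed.

### The measurement

At time $Mt$ we measure the commuting observables $V$ and $(K_a)_{a\in\mathcal A}$. Let $E_a$ be the value found for $K_a$, and put $\Theta=V/|V|$. Atom $a$ is *excited* if $E_a>0$.

A *test function* is a real Borel function $h(X,E)$, smooth in $X$, bounded together with all its $X$-derivatives, and satisfying $h(X,0)=0$. Put
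$$\mathcal N(h)=\sum_{a\in\mathcal A}h(a/M,E_a),\qquad \mathfrak m_\theta(h)=\int_0^t n(X_\theta)\,v_\theta\int h(X_\theta,E)\,\sigma_{v_\theta}(dE)\,ds .$$
We also write $\mathcal N(h)$ for the corresponding operator.

For each configuration $\mathcal A$, Born's rule gives a law for the outcome, with expectation $\mathbf E_{\mathcal A}$. We write $Y_M\Rightarrow Y$ if $\mathbf E_{\mathcal A}F(Y_M)$ converges in $\mathbb P$-probability to the mean of $F(Y)$, for every bounded continuous $F$. This is a statement about a typical fixed gas, and is stronger than convergence on average over gases.

**Theorem.** *Let $\theta$ have law $\nu$.*

**(i) One track.** *We have $\Theta\Rightarrow\theta$. For every $\epsilon>0$, the Born probability that*
$$\big||V|-v_\Theta(t)\big|<\epsilon\quad\text{and}\quad \operatorname{dist}\big(a/M,\,[0,\ell_\Theta(t)]\Theta\big)<\epsilon\ \text{ for every excited }a\tag{2.5}$$
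*tends to $1$ in $\mathbb P$-probability. For $F\in C_b^\infty(\mathbb R^6)$, the expectation of $\operatorname{Op}(F)$ at time $Mt$ tends to $\int F(X_\theta(t),V_\theta(t))\,d\nu$ in $\mathbb P$-probability.*

**(ii) Poisson tracks.** *If $\Lambda_*<\infty$, then $(\Theta,\mathcal N(h))\Rightarrow(\theta,\Pi(h))$. Given $\theta$, $\Pi$ is a Poisson process on $\mathbb R^3\times(0,\infty)$ of intensity $\Lambda_*\mathfrak m_\theta$.*

**(iii) Continuous tracks.** *If $\Lambda_*=\infty$, then $(\Theta,\Lambda^{-1}\mathcal N(h))\Rightarrow(\theta,\mathfrak m_\theta(h))$.*

**(iv) Straggling.** *Let $g=1$ and let $\rho$ be constant. For $\lambda\in\mathbb R$ put*
$$\varphi(V)=\tfrac\lambda2\big(|V|^2-v_\Theta(t)^2\big)-\rho\,\mathfrak m_\Theta(h),\qquad \mathcal Y=\sqrt M\big(\varphi(V)+M^{-1}\mathcal N(h)\big).$$
*Then $(\Theta,\mathcal Y)\Rightarrow(\theta,\varsigma_\theta\xi)$, where $\xi$ is an independent standard Gaussian and*
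$$\varsigma_\theta^2=\rho\int_0^t n(X)\,\big\langle\big(h(X,K)+q\cdot\nabla_VG_s(X,V)\big)^2\big\rangle_V\Big|_{(X_\theta(s),V_\theta(s))}ds .\tag{2.6}$$
*Here*
$$G_s(X,V)=\varphi(V(t))+\rho\int_s^tn(X(s'))\langle h(X(s'),K)\rangle_{V(s')}\,ds',$$
*computed along the solution of (2.4) that equals $(X,V)$ at time $s$.*

Since test functions form a vector space, the theorem also gives joint laws for several test functions.

### Examples

| Regime | $g$ | $\rho$ | Atoms | Collisions |
|---|---|---|---|---|
| Hamiltonian of [3] | $1/M$ | $\sim M$ | $\sim M^4$ | $\sim1$ |
| Dilute gas | $1$ | $\sim1/M$ | $\sim M^2$ | $\sim1$ |
| Fixed density | $1$ | $\sim1$ | $\sim M^3$ | $\sim M$ |

For the first row, measure lengths, energies and times in [3] in units of $\varepsilon$. This gives case (b) with $M=1/\varepsilon$, $g=\varepsilon$ and the spherical wave above. Here $g_*=0$, and Plancherel's theorem applied to (2.3) gives the Bethe-type formula
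$$\sigma_v(\{k\})=\frac1{2\pi v^2}\int_{k/v}^\infty|\widehat{\mathcal V}(\kappa)|^2\,e^{-\kappa^2/2}\frac{(\kappa^2/2)^k}{k!}\,\kappa\,d\kappa,\qquad k\ge1,$$
where $\widehat{\mathcal V}(|q|)=\int e^{-iq\cdot y}\mathcal V(y)\,dy$.

For the last row, take $n$ radial, $h=0$ and $\lambda=1$. By symmetry, $\nabla_VG_s=\kappa_sV$ on the track, with $\kappa_s=\partial(v(t)^2)/\partial(v(s)^2)$. Since $w\cdot qA=-KA$ by Lemma 1, (2.6) becomes a straggling formula of Bohr's type:
$$\varsigma^2=\rho\int_0^t\kappa_s^2\,n\,v\int E^2\sigma_v(dE)\,ds .$$

## 3. One atom

Fix a radial $\chi\in C_c^\infty(\mathbb R^3;[0,1])$, equal to $1$ for $|r|\le\frac12$ and to $0$ for $|r|\ge1$. For $R\ge1$ put $W^R(r)=\chi(r/R)W(r)$, and let $W^\infty=W$. A superscript $R$ means that $W^R$ replaces $W$.

In case (a) let $\mathfrak h_m=\mathfrak h$. In case (b) let $\mathfrak h_m=D(K^m)$, with norm $\|(1+K)^m\cdot\|$. For integers $m,l\ge0$, uniformly in $R$,
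$$\|\partial^\alpha W^R(r)\|_{\mathfrak h_{m+l}\to\mathfrak h_m}\le C(1+|r|)^{-2l}.\tag{3.1}$$
In case (b) this holds because the norm of $\mathfrak h_m$ is equivalent to $\sum_{|\beta|+|\gamma|\le2m}\|y^\beta\partial^\gamma\cdot\|$, and $|\partial^\gamma\mathcal V(r-y)|\le C(1+|r|)^{-2l}(1+|y|)^{2l}$.

In case (b) we also use $\widetilde K(r)=K+gW^R(r)+c_0$, with $c_0$ chosen so that $\widetilde K\ge1$. For $m\ge1$, uniformly in $r$, $g$ and $R$,
$$\|\widetilde K(r)^m\cdot\|\asymp\|\cdot\|_{\mathfrak h_m},\qquad \|\nabla(\widetilde K^m)(r)\|_{\mathfrak h_{m-1+l}\to\mathfrak h}\le C(1+|r|)^{-2l}.\tag{3.2}$$
The first statement follows by induction, since $\widetilde K^m-(1+K)^m$ is bounded from $\mathfrak h_{m-1}$ to $\mathfrak h$. The second follows from the product rule and (3.1).

**Lemma 1.** *Let $P=h(K)q^\alpha$, with $h$ Borel and $|h|\le1$. Uniformly in $h$, $g\in[0,1]$, $R$, and $w$ in compact subsets of $\mathbb R^3\setminus\{0\}$:*

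- *$\langle P\rangle_w^R$ and all its derivatives in $(w,g)$ are bounded;*
- *$\langle P\rangle^R_w-\langle P\rangle_w$ and all its derivatives are $O(R^{-\infty})$.*

*Moreover, $\langle h(K)\rangle_w$ depends only on $|w|$, and*
$$w\cdot q\,A=-KA,\qquad \langle q\rangle_w=-S(|w|)\,w/|w|.$$

*Proof.* The propagators $U^R_{b,w}(s,s')$ are bounded on each $\mathfrak h_m$, uniformly in all parameters. Only case (b) needs an argument. The Dyson series shows that they preserve $\mathfrak h_m$. For a solution $\xi(s)$, (3.2) with $l=1$ gives
$$\Big|\frac d{ds}\|\widetilde K(b+sw)^m\xi(s)\|\Big|\le C(1+|b+sw|)^{-2}\,\|\widetilde K(b+sw)^m\xi(s)\|,$$
and Gronwall's inequality applies. It follows that
$$U_{b,w}^R(s,-\infty)\phi=\phi-ig\int_{-\infty}^sU_{b,w}^R(s,s')W^R(b+s'w)\phi\,ds'\tag{3.3}$$
exists and that (2.3) converges.

Shifting $s$ in (2.3) gives $A^R(b+sw,w)=e^{-isK}A^R(b,w)$. So $\langle A^R,PA^R\rangle$ is constant on lines parallel to $w$. Working locally in $w$, choose coordinates with $w_1>0$. Then
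$$\langle P\rangle_w^R=w_1\int_{\{b_1=0\}}\langle A^R,PA^R\rangle\,db,$$
and on this plane $|b+sw|\ge(|b|+|s|)/C$.

By Duhamel's formula, each derivative of $A^R$ in $(b,w,g)$ is a finite sum of time-ordered integrals, applied to $\phi$. Each integrand is a product of propagators and of one factor $s^j(\partial^\gamma W^R)(b+sw)$ for each integration variable $s$. There is at least one such factor. By (3.1), for any $l$ and $m$, each factor is $O((1+|b|+|s|)^{-l})$ as a map from some $\mathfrak h_{m'}$ to $\mathfrak h_m$. Since $\phi\in\bigcap_m\mathfrak h_m$, all derivatives of $A^R$ decrease rapidly on the plane.

In $A^R-A$, each term contains a factor in which $W^R-W$ replaces $W^R$. This difference is supported in $|r|\ge R/2$, which gives the extra factor $O(R^{-\infty})$.

Differentiating $A(b+sw,w)=e^{-isK}A(b,w)$ shows that $A\in D(K)$ and $w\cdot qA=-KA$. Hence $S$ is finite and $w\cdot\langle q\rangle_w=-|w|S(|w|)$. Finally, $A(\mathcal Rb,\mathcal Rw)=\pi(\mathcal R)A(b,w)$, with the natural representation in case (b). So $\langle h(K)\rangle_w$ is radial and $\langle q\rangle_w$ is parallel to $w$. ∎

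Let $\mathfrak k=L^2(\mathbb R^3,dr;\mathfrak h)$. On functions of $r$ we write $q=-i\nabla_r$. For $R<\infty$, the state of the atom during the collision is
$$u(r,w)=U^R_{r,w}(0,-\infty)\phi .$$

**Lemma 2.** *Let $w$ range over a compact subset of $\{w_1>0\}$. Then $u$ is smooth, and*
$$(w\cdot q+K+gW^R)u=0,\tag{3.4}$$
$$\|e^{-r_1/R}\partial_r^\alpha\partial_w^\beta(u-\phi)\|_{\mathfrak k}\le C_{\alpha\beta}\,g\,R^{C_{\alpha\beta}}.\tag{3.5}$$
*If $P=h(K)q^\alpha$ with $h$ bounded, and either $\alpha\ne0$ or $h(0)=0$, then*
$$\int\langle u,i[W^R,P]u\rangle\,dr=g\,\langle P\rangle^R_w.\tag{3.6}$$

*Proof.* By (3.3), $u=\phi$ unless $|r+sw|\le R$ for some $s\le0$. In that case $r_1\ge-R$ and $|s|+|r|\le C(r_1+2R)$. Duhamel's formula bounds each derivative of $u-\phi$ by $Cg$ times a power of $r_1+2R$. This gives (3.5).

Differentiating $u(r+sw,w)=U^R_{r,w}(s,0)u(r,w)$ at $s=0$ gives $u\in D(K)$ and (3.4). As $K$ is closed, the derivatives of $u$ also lie in $D(K)$.

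By (3.4),
$$w\cdot\nabla\langle u,Pu\rangle=g\langle u,i[W^R,P]u\rangle .$$
Integrate this between two distant planes orthogonal to $w$. On the upstream plane, $u=\phi$ and $P\phi=0$. On the downstream plane, $u=\phi+gA^R$, so
$$\langle u,Pu\rangle=g\,h(0)\,q^\alpha\langle\phi,A^R\rangle+g^2\langle A^R,PA^R\rangle .$$
The function $\langle\phi,A^R\rangle$ is constant along $w$ and has compact support in the plane. The first term therefore integrates to zero, which proves (3.6). ∎

## 4. The forward model

Sections 4–8 treat one sector of directions. Fix a compact set $\Sigma\subset\mathbb S^2$ contained in an open hemisphere, which we take to be $\{\theta_1>0\}$. Fix deterministic vectors $\psi$, depending on $M$, that satisfy $\|\psi\|\le1$ and (2.2). Assume that the spectral measure $\nu_\psi$ of $p/|p|$ in $\psi$ is supported in $\Sigma$ and converges weakly to a measure $\nu_\Sigma$.

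From now on $R=M^\delta$ with $\delta>0$ small, and $M$ is large. We write $O_*(y)$ for a quantity bounded by $CR^{C'}y$. The constants are deterministic and independent of $M$, and $C'$ is independent of $\delta$. Only finitely many exponents $C'$ occur, so we can fix $\delta$ such that $R^{C'}\le M^{1/4}$ for all of them.

### The modified kinetic energy

The set $\mathcal K=\{V_\theta(s):\theta\in\Sigma,\ 0\le s\le t\}$ lies in the interior of a cylinder $I\times D$, with $I\subset(0,\infty)$ a compact interval and $D\subset\mathbb R^2$ a disc. There is a real function $\omega$ such that $\omega-V_1\in C_c^\infty$ and
$$\omega=\tfrac12|V|^2\ \text{ on }I\times D,\qquad \partial_1\omega\ge2c>0\ \text{ on }\mathbb R^3 .$$

To construct it, take
$$\omega=V_1+\beta_3(V_\perp)\big(\beta_1(V_1)+\tfrac12\beta_2(V_1)|V_\perp|^2\big),\qquad \beta_j\in C_c^\infty .$$
Choose $\beta_1=V_1^2/2-V_1$ on $I$, with $1+\beta_1'\ge3c$ everywhere. Choose $0\le\beta_3\le1$ with $\beta_3=1$ on $D$. Then choose $\beta_2=1$ on $I$, with $\sup|\beta_2'|$ small enough.

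Write $w(V)=\nabla\omega(V)$ and $\omega(V)=V_1+\int\hat\omega(\xi)e^{i\xi\cdot V}d\xi$. Define
$$T(p)=p_1+M\int_{|\xi|\le M}\hat\omega(\xi)\,e^{i\xi\cdot p/M}\,d\xi .$$
The operator $T(p)-p_1$ is a superposition of translations by at most $1$. Since $\hat\omega$ decreases rapidly, $T(p)-M\omega(p/M)$ and its derivatives are $O(M^{-\infty})$. Taylor's formula gives
$$|T(p+k)-T(p)-w(p/M)\cdot k|\le C(1+|k|^2)/M\qquad(k\in\mathbb C^3,\ |\operatorname{Im}k|\le1).\tag{4.1}$$

The **forward model** is
$$H'=T(p)+\sum_aK_a+\mathcal W(x),\qquad \mathcal W(x)=g\sum_aW_a^R(x-a).$$
It is a bounded perturbation of $p_1+\sum_aK_a$. Put $\Psi'(\tau)=e^{-i\tau H'}(\psi\otimes\phi^{\otimes\mathcal A})$.

Let $\mathcal F=1+g\sup_x\#\{a\in\mathcal A:|x-a|\le R\}$. Then
$$\|\partial^\alpha\mathcal W\|\le C_\alpha\mathcal F,\qquad \mathbb E\mathcal F^2=O_*(1).\tag{4.2}$$
For the second bound, note that each ball of radius $R$ meeting the chamber lies in one of $CM^3$ fixed balls of radius $2R$. The number $N$ of atoms in such a ball satisfies $\mathbb Ee^{gN}\le e^{C\rho gR^3}$. By (2.1), $\mathbb P(\mathcal F>1+s)\le CM^3e^{CR^3-s}$, which suffices.

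**Lemma 3 (damping).** *Let $\widehat H$ be $H'$ with $T(p)$ replaced by $T(p-i\mathbf e_1/R)$. For every configuration and all $\tau\ge0$,*
$$\|e^{-i\tau\widehat H}\|\le e^{-c\tau/R}.$$
*If both $\Psi$ and $e^{-x_1/R}\Psi$ lie in $\mathcal H$, then $e^{-x_1/R}e^{-i\tau H'}\Psi=e^{-i\tau\widehat H}e^{-x_1/R}\Psi$.*

*Proof.* The operator $\widehat H$ is self-adjoint plus bounded. By (4.1), its imaginary part is at most $-2c/R+C/M\le-c/R$. This gives the norm bound.

For the identity, expand in the Dyson series around $p_1+\sum_aK_a$. The perturbation consists of multiplication operators and translations by at most $1$, so the series converges in both the weighted and the unweighted norm. The identity holds term by term, because $e^{-x_1/R}\,p\,e^{x_1/R}=p-i\mathbf e_1/R$. ∎

The next lemma controls the part of the interaction that was cut off.

**Lemma 4.** *For every configuration, every $a\in\mathcal A$ and every $\tau\le Mt$, the norm of $\Psi'(\tau)$, with $\mathfrak h_m$ in place of $\mathfrak h$ in the factor $a$, is at most $C_mMR^m$.*

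*Proof.* Only case (b) needs an argument. Let $\widetilde K=\widetilde K_a(x-a)$, and let $1_a$ be the indicator of $\{|x-a|\le R+1\}$. The Dyson series shows that $\Psi'(\tau)$ lies in the domain of $(1+|p|)(1+\sum_bK_b)^m$ for all $m$. This justifies the computations below.

The only term of $H'$ that fails to commute with $\widetilde K$ is $T(p)$. We have
$$[T,\widetilde K^m]=-i\partial_1(\widetilde K^m)+M\int_{|\xi|\le M}\hat\omega(\xi)\big(\widetilde K_a(x-a+\xi/M)^m-\widetilde K_a(x-a)^m\big)e^{i\xi\cdot p/M}d\xi .$$
By (3.2) with $l=0$, the vector $[T,\widetilde K^m]\Psi'$ has norm at most $C_m\|1_a\widetilde K^{m-1}\Psi'\|$. It also lies in the range of $1_a$. Duhamel's formula reads
$$\widetilde K^m\Psi'(\tau)=e^{-i\tau H'}\widetilde K^m\Psi'(0)+i\int_0^\tau e^{-i(\tau-s)H'}[T,\widetilde K^m]\Psi'(s)\,ds .$$

Lemma 3 gives $\|1_ae^{-i\tau H'}1_a\|\le Ce^{-c\tau/R}$. Hence $y_m=\sup_{\tau\le Mt}\|1_a\widetilde K^m\Psi'(\tau)\|$ satisfies $y_m\le C_m(1+Ry_{m-1})$, and so $y_m\le C_mR^m$. Using Duhamel's formula once more, $\|\widetilde K^m\Psi'(\tau)\|\le C_m(1+Mt\,y_{m-1})$. ∎

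## 5. Adding one atom

Fix $\mathcal A$. For $a\in\mathbb R^3$, let $\Psi^a(\tau)\in\mathfrak h\otimes\mathcal H$ be the forward evolution for the configuration $\mathcal A\cup\{a\}$.

We treat $a$ as a variable and pass from $(a,x)$ to $(r,x)$, where $r=x-a$. This identifies $L^2(da;\mathfrak h\otimes\mathcal H)$ unitarily with $\mathfrak k\otimes\mathcal H$, and turns $p$ into $p+q$. A bounded $\mathfrak k$-valued function of $V$ acts as a Fourier multiplier from $\mathcal H$ to $\mathfrak k\otimes\mathcal H$. Define
$$\Xi(\tau)=e^{-r_1/R}\big(\Psi^a(\tau)-\phi\otimes\Psi'(\tau)\big),\qquad B(V)=e^{-r_1/R}\big(u(r,w(V))-\phi\big),$$
and put $d(\tau)=e^{-c\tau/R}+\mathcal F/M$.

The next lemma is the main estimate. It says that an atom near the particle is in the state $u$, however many collisions have already taken place.

**Lemma 5.** *For every configuration and all $\tau\ge0$, in the norm of $\mathfrak k\otimes\mathcal H$,*
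$$\|\Xi(\tau)\|=O_*(g),\qquad \|\Xi(\tau)-B\Psi'(\tau)\|=O_*(g\,d(\tau)).$$

*Proof.* Put $\tilde q=q-i\mathbf e_1/R$ and $j=ge^{-r_1/R}W^R(r)\phi\in\mathfrak k$. In the new variables, the operator $\widehat H$ for the configuration $\mathcal A\cup\{a\}$ becomes
$$H^+=H'+T(p+\tilde q)-T(p)+K+gW^R(r),$$
where $K$ and $W^R$ act on the added atom. Duhamel's formula and Lemma 3 give
$$\Xi(\tau)=-i\int_0^\tau e^{-i(\tau-s)H^+}\,j\otimes\Psi'(s)\,ds,\qquad \|e^{-isH^+}\|\le e^{-cs/R}.\tag{5.1}$$
This proves the first bound.

By (3.4), $(w(V)\cdot\tilde q+K+gW^R)B(V)=-j$. Therefore
$$(H^+B-BH')\Psi=-j\otimes\Psi+\mathcal E\Psi,$$
where
$$\mathcal E=\big(T(p+\tilde q)-T(p)-w(V)\cdot\tilde q\big)B+[\mathcal W,B].$$
This holds on the core $D(p_1)\cap D(\sum_bK_b)$. It extends to $D(H')$ because $\mathcal E$ is bounded, as we now show.

The first term of $\mathcal E$ is $O_*(g/M)$, by (4.1) and (3.5). For the second, note that $B$ is constant outside a fixed compact set. By (3.5),
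$$B(V)=B_\infty+\int\hat B(\xi)e^{i\xi\cdot V}d\xi,\qquad \int|\xi|\,\|\hat B(\xi)\|_{\mathfrak k}\,d\xi=O_*(g).$$
The operator $e^{i\xi\cdot V}$ is a translation by $\xi/M$, so $\|[\mathcal W,e^{i\xi\cdot V}]\|\le C\mathcal F|\xi|/M$. Hence $\|\mathcal E\|=O_*(g\mathcal F/M)$.

Differentiate $e^{-i(\tau-s)H^+}B\Psi'(s)$ in $s$, integrate, and subtract the result from (5.1). This gives
$$\Xi(\tau)-B\Psi'(\tau)=-e^{-i\tau H^+}B\Psi'(0)-i\int_0^\tau e^{-i(\tau-s)H^+}\mathcal E\Psi'(s)\,ds .$$
The damping in (5.1) now gives the second bound. ∎

## 6. A closed equation for the particle and the excitations

### Symbol calculus

For $1\le\Gamma\le\sqrt M$, write $f\in\mathcal S_\Gamma$ if $|\partial^\alpha_{X,V}f|\le C_\alpha\Gamma^{|\alpha|}$ for all $\alpha$, uniformly in $M$. The Calderón–Vaillancourt theorem [19] bounds the $L^2$ operator norm of a pseudodifferential operator by finitely many sup norms of derivatives of its symbol. Applied to $f(x/M,p/M)$, it gives $\|\operatorname{Op}f\|\le C$ for $f\in\mathcal S_\Gamma$.

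We use the exact identities
$$\begin{aligned}e^{i\xi\cdot V}\operatorname{Op}f&=\operatorname{Op}\big(e^{i\xi\cdot V}f(X+\xi/M^2,V)\big),\\ \operatorname{Op}(f)\,e^{ik\cdot x}&=e^{ik\cdot x}\operatorname{Op}\big(f(X,V+k/M)\big).\end{aligned}\tag{6.1}$$
Fourier inversion and Taylor's formula give two consequences. First, for a fixed $\zeta\in C_c^\infty$,
$$[\zeta(V),\operatorname{Op}f]=-iM^{-2}\operatorname{Op}(\nabla\zeta\cdot\nabla_Xf)+O(\Gamma^2M^{-4}).\tag{6.2}$$
For $\zeta=V_1$ this holds with no remainder. Second, let $Y(x)$ be a $\mathcal B(\mathfrak h)$-valued function with uniformly bounded derivatives, supported in a ball of radius $4R$. With $D=-i\nabla$, for every $k$,
$$\operatorname{Op}(f)\,Y=\sum_{|\alpha|<k}\frac{M^{-|\alpha|}}{\alpha!}(D^\alpha Y)\operatorname{Op}(\partial_V^\alpha f)+O\big(R^3(\Gamma/M)^k\big).\tag{6.3}$$

### Averaging over the added atom

For an operator $L$ acting on $\mathfrak h$-valued functions of $r$, write $\langle\!\langle L\rangle\!\rangle=\int\langle u,Lu\rangle\,dr$, with $u=u(r,w(V))$.

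**Lemma 6.** *Let $L(X,r)\in\mathcal B(\mathfrak h)$ be smooth, uniformly bounded together with all its $X$-derivatives, and zero unless $X\in\operatorname{supp}n$ and $|r|\le R$. Let $Z$ be a unitary operator on $\mathfrak h^{\otimes\mathcal A}$, and let $f\in\mathcal S_\Gamma$. At any time $\tau\ge0$, with $L$ acting on the added atom,*
$$\int\langle\Psi^a,Z\,L(\tfrac aM,x-a)\operatorname{Op}(f)\Psi^a\rangle\,da=\sum_{|\beta|\le1}M^{-|\beta|}\big\langle\Psi',Z\operatorname{Op}\big(\langle\!\langle Lq^\beta\rangle\!\rangle\,\partial_V^\beta f\big)\Psi'\big\rangle+O_*(d).$$
*If $\langle\phi,L(X,r)\phi\rangle=0$ identically, the error is $O_*(gd)$.*

*Proof.* Let $\chi_1(r)=\chi(r/4R)$, which equals $1$ near the $r$-support of $L$. By (6.3), we may replace both copies of $\Psi^a$ by $\chi_1\Psi^a$, at a cost $O(M^{-\infty})$. This is negligible, since $1/(gd)\le CM^2$.

Put $u_1(V)=\chi_1u(\cdot,w(V))\in\mathfrak k$. By Lemma 5, $\chi_1\Psi^a$ and $u_1(V)\Psi'$ have norms $O_*(1)$ and differ by $O_*(gd)$. Up to $O_*(gd)$, the left side is therefore
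$$\big\langle u_1(V)\Psi',\ Z\,L(X-r/M,r)\operatorname{Op}\big(f(X,V+q/M)\big)\,u_1(V)\Psi'\big\rangle .$$
Here the quantization is taken for each fixed value of $q$, as in (6.1). We make three replacements.

1. Replace $L(X-r/M,r)$ by $L(X,r)$. This costs $O_*(1/M)$.
2. Replace $f(X,V+q/M)$ by $f+M^{-1}q\cdot\nabla_Vf$. For fixed $q$, the remainder has operator norm at most $C|q|^2\Gamma^2/M^2$. By (3.5), this costs $O_*(1/M)$.
3. Move $u_1(V)^*$ inside the symbol. Expanding $u_1$ in a Fourier integral, as in Lemma 5, and using (6.1) shows that this costs $O_*(\Gamma/M^2)$. The factors $L(X,r)$ and $q^\beta u_1(V)$ enter the symbol exactly, because they stand to its left and right respectively.

Since $\chi_1=1$ near the support of $L$, the result is the stated main term. Since $d\ge1/M$, the error is $O_*(d)$.

Now suppose $\langle\phi,L\phi\rangle=0$, and write $u_1=\chi_1\phi+\chi_1(u-\phi)$. The term with $\chi_1\phi$ on both sides vanishes before and after each replacement. All other terms carry a factor $g$, by (3.5). ∎

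### The equation

Let $h$ be a test function and let $0\le\eta\le1$. Put $z=z(X)=e^{i\eta h(X,K)}$ and
$$\mathbb M_s(f)=\mathbb E\big\langle\Psi'(Ms),\,e^{i\eta\mathcal N(h)}\operatorname{Op}(f)\,\Psi'(Ms)\big\rangle .$$
With one-atom quantities taken at the coupling $g$, define
$$\mathcal Lf=w(V)\cdot\nabla_Xf+\Lambda\,n(X)\Big\langle(z-1)f+z\Big(\frac{q\cdot\nabla_Vf}M+\frac{(q\cdot\nabla_V)^2f}{2M^2}\Big)\Big\rangle_{w(V)} .$$

**Proposition 7.** *Let $s\mapsto f_s$ be $C^1$ with values in $C_b^\infty$, and let $f_s\in\mathcal S_\Gamma$ uniformly in $s$. Uniformly for $t'\le t$,*
$$\mathbb M_{t'}(f_{t'})-\mathbb M_0(f_0)=\int_0^{t'}\mathbb M_s\big((\partial_s+\mathcal L)f_s\big)\,ds+O_*\Big(\frac{\Lambda\eta+\Gamma}M\Big).$$

*Proof.* The commutator of $H'$ with $e^{i\eta\mathcal N(h)}\operatorname{Op}f$ has norm at most $C_M(1+|\mathcal A|)$. We may therefore use Heisenberg's equation under $\mathbb E$.

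The operators $K_a$ do not contribute. By (6.2), the kinetic term contributes
$$iM[T,\operatorname{Op}f]=\operatorname{Op}(w\cdot\nabla_Xf)+O(1/M).$$

Atom $a$ contributes $iMg\,[W_a^R,z_a\operatorname{Op}f]$, multiplied by the factors $z_b$ of the other atoms. Here $z_b=e^{i\eta h(b/M,K_b)}$. Write
$$[W_a^R,z_a\operatorname{Op}f]=[W_a^R,z_a]\operatorname{Op}f+z_a[W_a^R,\operatorname{Op}f],$$
and expand the last commutator by (6.3) with $k=10$. Since $g\,\mathbb E|\mathcal A|\le CM^3$, the remainders contribute $O_*(1/M)$ in total.

The Mecke formula [20, Theorem 4.1] states that, for integrable $\Phi$,
$$\mathbb E\sum_{a\in\mathcal A}\Phi(a,\mathcal A)=\rho\int n(a/M)\,\mathbb E\,\Phi(a,\mathcal A\cup\{a\})\,da .$$
It turns the remaining terms into
$$\rho gM\sum_{|\alpha|<10}M^{-|\alpha|}\,\mathbb E\int\langle\Psi^a,Z\,L_\alpha(\tfrac aM,x-a)\operatorname{Op}(\partial_V^\alpha f)\Psi^a\rangle\,da,$$
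where $Z=\prod_{b\in\mathcal A}z_b$ and
$$L_0=i\,n\,[W^R,z],\qquad L_\alpha=-\frac i{\alpha!}\,n\,z\,D^\alpha W^R\quad(\alpha\neq0).$$

Apply Lemma 6 to each term. The function $L_0$ is $O(\eta)$ together with all its derivatives. It satisfies $\langle\phi,L_0\phi\rangle=0$, because $z\phi=z^*\phi=\phi$. Its error is therefore $O_*(\Lambda\eta\,d)$. The other errors are $O_*(\rho g\Gamma d)=O_*(\Gamma d)$. By (4.2),
$$\int_0^t\mathbb E\,d(Ms)\,ds=O_*(1/M),$$
so these errors have the required size.

We are left with $\mathbb M_s$ applied to the symbol
$$\rho gM\sum_{|\alpha|<10}\ \sum_{|\beta|\le1}\frac{M^{-|\alpha+\beta|}}{\beta!}\,\langle\!\langle L_\alpha q^\beta\rangle\!\rangle\,\partial_V^{\alpha+\beta}f .$$
Delete the terms with $|\alpha+\beta|\ge3$, at a cost $O_*(\Gamma^3/M^2)=O_*(\Gamma/M)$. Add the terms with $\alpha=0$ and $|\beta|=2$. For these, $q^\beta u$ carries a factor $g$, so the cost is $O_*(\Lambda\eta\Gamma^2/M^2)=O_*(\Lambda\eta/M)$.

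Leibniz's rule gives
$$\sum_{\alpha+\beta=\gamma}\frac{L_\alpha q^\beta}{\beta!}=\frac{n}{\gamma!}\,i[W^R,zq^\gamma].$$
Apply (3.6) with $P=zq^\gamma$ for $\gamma\ne0$, and with $P=z-1$ for $\gamma=0$. This gives the collision term of $\mathcal L$, with $\langle\cdot\rangle^R$ in place of $\langle\cdot\rangle$. By Lemma 1, removing the superscript costs $O(M^{-\infty})$. ∎

## 7. Solving the equation

For $f\in\mathcal S_\Gamma$ we have
$$\operatorname{Op}f=f(0,V)+X\cdot\operatorname{Op}\Big(\int_0^1(\nabla_Xf)(sX,V)\,ds\Big).$$
Together with (2.2), this gives
$$\mathbb M_0(f)=\int f(0,v_0\theta)\,\nu_\psi(d\theta)+O(\Gamma/M).\tag{7.1}$$

Let $\Phi_s$ be the flow of the vector field
$$\mathcal D=w(V)\cdot\nabla_X+\mu\,n(X)\langle q\rangle_{w(V)}\cdot\nabla_V .$$
By Lemma 1, the coefficients of $\mathcal D$ are bounded in $C_b^\infty$ and converge uniformly as $M\to\infty$. For $V\in I\times D$, the limit is the vector field of (2.4). Hence
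$$\Phi_s(0,v_0\theta)\to(X_\theta(s),V_\theta(s))\quad\text{uniformly in }\theta\in\Sigma,\ s\le t.\tag{7.2}$$

**Lemma 8 (localization).** *Let $\zeta\in C_b^\infty$ depend only on $X$ or only on $V$, and fix $\epsilon>0$. Then*
$$\mathbb E\|\zeta\,\Psi'(Mt')\|^2=O_*(1/M),$$
*uniformly over all $t'\le t$ such that $\zeta$ vanishes on the $\epsilon$-neighbourhood of $\{(X_\theta(t'),V_\theta(t')):\theta\in\Sigma\}$.*

*Proof.* In Proposition 7 take $\eta=0$, $\Gamma=1$ and $f_s=|\zeta|^2\circ\Phi_{t'-s}$. Then $(\partial_s+\mathcal D)f_s=0$, so $(\partial_s+\mathcal L)f_s\in M^{-1}\mathcal S_1$. By (7.2), $f_0(0,v_0\theta)=0$ on $\Sigma$ for large $M$. Now use (7.1). ∎

Let $F\in C_b^\infty(\mathbb R^6)$ and put $F_\theta=F(X_\theta(t),V_\theta(t))$. For parts (ii), (iii) and (iv) of the theorem, define an observable $\mathsf Y$ and a continuous function $y$ on $\mathbb S^2$:

| Part | $\mathsf Y$ | $y(\theta)$ |
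|---|---|---|
| (ii) | $e^{i\mathcal N(h)}\operatorname{Op}F$ | $F_\theta\exp\big(\Lambda_*\mathfrak m_\theta(e^{ih}-1)\big)$ |
| (iii) | $e^{i\mathcal N(h)/\Lambda}\operatorname{Op}F$ | $F_\theta\exp\big(i\,\mathfrak m_\theta(h)\big)$ |
| (iv) | $e^{i\mathcal N(h)/\sqrt M}\operatorname{Op}\big(Fe^{i\sqrt M\varphi}\big)$ | $F_\theta\exp(-\varsigma_\theta^2/2)$ |

In the last row, $\varphi$ is replaced by a real $C_c^\infty$ function that agrees with it near $\{V_\theta(t):\theta\in\mathbb S^2\}$.

**Proposition 9.** *In each case, $\mathbb E\langle\Psi'(Mt),\mathsf Y\Psi'(Mt)\rangle\to\int y\,d\nu_\Sigma$.*

*Proof.* For (ii) take $\eta=1$, and for (iii) take $\eta=1/\Lambda$. In both cases take $\Gamma=1$. Then $\Lambda\eta$ is bounded, and $k=\Lambda n\langle z-1\rangle_{w(V)}$ belongs to $\mathcal S_1$. Put
$$f_s=(F\circ\Phi_{t-s})\exp\int_0^{t-s}k\circ\Phi_{s'}\,ds' .$$
This function solves $(\partial_s+\mathcal D+k)f_s=0$, so $(\partial_s+\mathcal L)f_s\in M^{-1}\mathcal S_1$. By (7.2) and Lemma 1, $f_0(0,v_0\theta)\to y(\theta)$ uniformly on $\Sigma$. Proposition 7 and (7.1) give the claim.

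For (iv) take $\eta=M^{-1/2}$ and $\Gamma=M^{1/2}$. Now $\Lambda=\rho M$, and $\mathcal D$ does not depend on $M$. Solve along the flow
$$(\partial_s+\mathcal D)G_s=-\rho n\langle h\rangle_{w(V)},\qquad G_t=\varphi,$$
$$(\partial_s+\mathcal D)J_s=\tfrac12\rho n\big\langle(h+q\cdot\nabla_VG_s)^2\big\rangle_{w(V)}J_s,\qquad J_t=F,$$
where $h=h(X,K)$. Both solutions lie in $C_b^\infty$, and $G_s$ is real. Near the trajectories with $\theta\in\Sigma$, $G_s$ is the function in the theorem.

Put $f_s=J_se^{i\sqrt MG_s}\in\mathcal S_\Gamma$. Expanding $z$ to second order gives
$$\begin{aligned}e^{-i\sqrt MG}(\partial_s+\mathcal L)f={}&i\sqrt M\,J\big((\partial_s+\mathcal D)G+\rho n\langle h\rangle\big)\\&+(\partial_s+\mathcal D)J-\tfrac12\rho n\big\langle(h+q\cdot\nabla_VG)^2\big\rangle J\quad\bmod M^{-1/2}\mathcal S_1 .\end{aligned}$$
The displayed terms vanish, so $(\partial_s+\mathcal L)f_s\in M^{-1/2}\mathcal S_\Gamma$.

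For $\theta\in\Sigma$ we have
$$G_0(0,v_0\theta)=\varphi(V_\theta(t))+\rho\,\mathfrak m_\theta(h)=0,\qquad J_0(0,v_0\theta)=y(\theta).$$
Proposition 7 and (7.1) show that the expectation equals $\int y\,d\nu_\psi+O_*(M^{-1/2})$. ∎

## 8. Return to the true dynamics

Let $\Omega$ be an open set containing $\mathcal T=\{X_\theta(s):\theta\in\Sigma,\ 0\le s\le t\}$. Let $H^\Omega$ be $H$ with the interaction kept only for the atoms in $M\Omega$. In particular $H^{\mathbb R^3}=H$. Put $\Psi^\Omega(\tau)=e^{-i\tau H^\Omega}(\psi\otimes\phi^{\otimes\mathcal A})$.

**Proposition 10.** $\ \mathbb E\|\Psi^\Omega(Mt)-\Psi'(Mt)\|=O_*(M^{-1/2})$.

*Proof.* Choose $\zeta_1\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\mathcal T$. Choose $\zeta_2\in C_c^\infty(\mathbb R^3;[0,1])$ equal to $1$ near $\mathcal K$ and supported in $I\times D$. Put $Q=\zeta_1(X)\zeta_2(V)$. This operator maps $D(H')$ into $D(H^\Omega)$.

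For large $M$, $\zeta_1(X)W^R(x-a)=0$ whenever $a\notin M\Omega$. Hence
$$\begin{aligned}H^\Omega Q-QH'={}&\Big[\frac{|p|^2}{2M},\zeta_1\Big]\zeta_2+Q\Big(\frac{|p|^2}{2M}-T\Big)+\zeta_1[\mathcal W,\zeta_2]\\&+g\sum_{a\in\mathcal A\cap M\Omega}(W-W^R)_a(x-a)\,Q .\end{aligned}$$
We estimate the four terms in order.

1. The first equals $-iM^{-1}\zeta_2(V)V\cdot\nabla\zeta_1(X)+O(M^{-3})$, by direct computation and (6.2).
2. The second is $O(M^{-\infty})$, since $\omega=|V|^2/2$ on the support of $\zeta_2$.
3. The third equals $iM^{-1}\zeta_1\nabla\mathcal W\cdot\nabla\zeta_2(V)+O(\mathcal F/M^2)$, by Fourier expansion of $\zeta_2$ and (4.2).
4. Applied to $\Psi'$, each summand of the fourth has norm at most $C_mR^{-2m}\cdot MR^m$, by (3.1) and Lemma 4. Since $m$ is arbitrary, this is $O(M^{-\infty})$.

For $\tau\le Mt$ we obtain
$$M\|(H^\Omega Q-QH')\Psi'\|\le C\|\nabla\zeta_1(X)\Psi'\|+C\mathcal F\|\nabla\zeta_2(V)\Psi'\|+C\mathcal F/M+|\mathcal A|\,O(M^{-\infty}).$$
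By Lemma 8, (4.2) and the Cauchy–Schwarz inequality, the right side has expectation $O_*(M^{-1/2})$. Duhamel's formula then gives
$$\mathbb E\|Q\Psi'(Mt)-e^{-iMtH^\Omega}Q\Psi'(0)\|=O_*(M^{-1/2}).$$
Finally, $\|(1-Q)\Psi'\|\le\|(1-\zeta_1)\Psi'\|+\|(1-\zeta_2)\Psi'\|$. So Lemma 8 allows us to remove $Q$ at both ends. ∎

## 9. Proof of the theorem

**Step 1: sectors.** Let $0<\epsilon_0<1$. Since $\nu$ is non-atomic and regular, there are finitely many disjoint compact sets $\Sigma_j\subset\mathbb S^2$ and functions $\vartheta_j\in C_c^\infty(\mathbb R^3\setminus\{0\};[0,1])$ such that $\vartheta_j$ is supported in the cone over $\Sigma_j$ and
$$\operatorname{diam}\Sigma_j\le\epsilon_0,\qquad \nu(\Sigma_j)\le\epsilon_0,\qquad \int\Big(1-\sum_j\vartheta_j(v_0\theta)\Big)^2d\nu\le\epsilon_0^2 .$$

Each $\psi_j=\vartheta_j(V)\psi_M$ satisfies the assumptions of Section 4, with limiting measure $\nu_j=\vartheta_j(v_0\theta)^2\nu$. The positive measure $\nu-\sum_j\nu_j$ has mass at most $2\epsilon_0$.

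Let $\mathcal T_j$ be the set $\mathcal T$ for the sector $\Sigma_j$. These compact sets meet only at $0$, and $0\notin\operatorname{supp}n$. They therefore have arbitrarily small neighbourhoods $\Omega_j$ such that the sets $\Omega_j\cap\operatorname{supp}n$ are disjoint.

Let $\Psi$ be the true state at time $Mt$, and put $\Psi_j=e^{-iMtH^{\Omega_j}}(\psi_j\otimes\phi^{\otimes\mathcal A})$. Apply Proposition 10 to each sector twice, once with $\mathbb R^3$ and once with $\Omega_j$. This gives
$$\limsup_{M\to\infty}\mathbb E\Big\|\Psi-\sum_j\Psi_j\Big\|\le\epsilon_0.\tag{9.1}$$

The compact sets $\{V_\theta(t):\theta\in\Sigma_j\}$ are disjoint. Choose $\zeta^j\in C_c^\infty$ equal to $1$ near them, with disjoint supports in arbitrarily small neighbourhoods of them. By Lemma 8 and Proposition 10,
$$\mathbb E\|(1-\zeta^j(V))\Psi_j\|\to0.\tag{9.2}$$

**Step 2: there is only one track.** Let $\Pi_{\rm bad}$ be the spectral projection onto the event that (2.5) fails. In the vector $\zeta^j(V)\Psi_j$, every atom outside $M\Omega_j$ is exactly in its ground state, and $V$ lies in $\operatorname{supp}\zeta^j$.

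The functions $\ell_\theta(t)$ and $v_\theta(t)$ are uniformly continuous in $\theta$. Hence $\Pi_{\rm bad}\zeta^j(V)\Psi_j=0$ once $\epsilon_0$ and the neighbourhoods are small enough, depending on $\epsilon$. By (9.1) and (9.2),
$$\limsup_{M\to\infty}\mathbb E\|\Pi_{\rm bad}\Psi\|\le\epsilon_0 .$$
Since $\epsilon_0$ can be arbitrarily small, the Born probability of (2.5) tends to $1$.

**Step 3: self-averaging.** Let $\mathsf Y$ be one of the observables of Section 7. For $j\ne k$, (6.2) gives $\|\zeta^j(V)\mathsf Y\zeta^k(V)\|\to0$. By (9.2), the cross terms $\langle\Psi_j,\mathsf Y\Psi_k\rangle$ tend to $0$ in $L^1(\mathbb P)$.

Since $h(X,0)=0$, the variable $Y_j=\langle\Psi_j,\mathsf Y\Psi_j\rangle$ depends only on $\mathcal A\cap M\Omega_j$. The $Y_j$ are therefore independent. They satisfy $|Y_j|\le C\|\psi_j\|^2$, with $C$ independent of the sectors. Thus
$$\limsup_{M\to\infty}\operatorname{Var}\sum_jY_j\le C\sum_j\nu(\Sigma_j)^2\le C\epsilon_0 .$$
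By Propositions 9 and 10, $\mathbb EY_j\to\int y\,d\nu_j$. Combining these facts with (9.1) gives
$$\limsup_{M\to\infty}\mathbb E\Big|\langle\Psi,\mathsf Y\Psi\rangle-\int y\,d\nu\Big|\le C\sqrt{\epsilon_0}.$$
Letting $\epsilon_0\to0$, we conclude that
$$\langle\Psi,\mathsf Y\Psi\rangle\to\int y\,d\nu\quad\text{in }L^1(\mathbb P).\tag{9.3}$$

**Step 4: the limit laws.** Taking $h=0$ in (9.3) proves the last assertion of (i).

Next take $F=e^{i\xi\cdot V}$, and replace $h$ and $\lambda$ by a common real multiple. Then $\langle\Psi,\mathsf Y\Psi\rangle$ is the joint characteristic function of $V$ and of $\mathcal N(h)$, $\Lambda^{-1}\mathcal N(h)$ or $\mathcal Y$, respectively. In case (iv), the modification of $\varphi$ matters only on an event of vanishing probability, by Step 2. The right side of (9.3) is the characteristic function of the claimed limit, jointly with $V_\theta(t)$.

Fourier inversion and dominated convergence now give convergence in $L^1(\mathbb P)$ of the Born expectation of every $C_c^\infty$ function of these variables. Since the limit is a probability measure, this extends to bounded continuous functions. Finally, $V\mapsto V/|V|$ is continuous at $V_\theta(t)\neq0$ and maps it to $\theta$. This proves $\Theta\Rightarrow\theta$ and parts (ii), (iii) and (iv). ∎
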